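\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarksnumbered]{hyperref}

\title{Global and equivariant rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gl}{\mathrm{Sp}^{\mathrm{gl}}}
\newcommand{\Bgl}{B_{\mathrm{gl}}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
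\newcommand{\bF}{\mathbb{F}}
\newcommand{\quot}{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{thm}{Theorem}

\begin{document}

\begin{abstract}
We prove that the global stable homotopy category, which encodes equivariant stable homotopy theory for all compact Lie groups at once, is rigid. The result is integral, and it persists with coefficients in any ring spectrum with countable homotopy groups. For a single compact Lie group $G$ we show that every model of the $G$-equivariant stable homotopy category agrees with $G$-spectra after completion at each prime, and that integrally there is only one $G$-equivariant model. For the circle group we prove integral rigidity with no equivariance hypothesis on the model. These results come from one criterion under which triangulated equivalences lift uniquely to stable $\infty$-categories.
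\end{abstract}
\maketitle

\section*{Introduction}

Passing from a stable homotopy theory to its triangulated homotopy category usually loses information. Modules over Morava $K$-theory $K(n)$, for instance, cannot be told apart at this level from differential graded modules over $K(n)_*$. A triangulated category is \emph{rigid} if nothing is lost, that is, if any two of its models are equivalent.

Schwede proved that the stable homotopy category is rigid \cite{Sch07}. The $K$-local category is rigid at the prime $2$ by work of Roitzheim \cite{Roi07}, but it has an exotic model for $p\geq5$ \cite{Fra96,Pat17}. Barnes and Roitzheim \cite{BR} began the study of the equivariant problem. They treated rational $G$-spectra for finite groups, profinite groups and the circle, and they asked what happens before rationalisation and for other compact Lie groups. The closest published result in the first direction is due to Patchkoria \cite{Pat16}. For finite $G$, he proved that the $2$-local category has a unique model among those that carry a suitable action of $G$-spaces, and he conjectured the same integrally. A $v_1$-local version appears in \cite{PR}. We know of no integral or $p$-adic result in the literature for a group of positive dimension.

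In this paper we work integrally and with all compact Lie groups. Our main example is the $\infty$-category $\Gl$ of global spectra \cite{Sch18}. Its objects are equivariant cohomology theories defined compatibly for every compact Lie group, such as equivariant $K$-theory, bordism and stable cohomotopy.

\begin{thm}[\textbf{Global Rigidity Theorem}]\label{main:global}
Let $\cD$ be a presentable stable $\infty$-category and let
\[
\Phi\colon \Ho(\Gl)\longrightarrow\Ho(\cD)
\]
be a triangulated equivalence. Then there is an equivalence $\Gl\simeq\cD$ which induces $\Phi$ on compact objects, and it is unique up to natural equivalence. The same holds for $\Gl\otimes\Mod_R$, for every ring spectrum $R$ with countable homotopy groups.
\end{thm}

The last sentence includes $R=K(n)$ and the $K$-local sphere at any prime. Thus the standard failures of rigidity disappear in the global setting.

For one group at a time we prove two results. We write $\Sp^G$ for genuine $G$-spectra, and we omit $\Sigma^\infty$ from the notation for orbits.

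\begin{thm}[\textbf{Rigidity for Compact Lie Groups}]\label{main:lie}
Let $G$ be a compact Lie group, $\cD$ a presentable stable $\infty$-category and $\Phi\colon\Ho(\Sp^G)\to\Ho(\cD)$ a triangulated equivalence.
\begin{enumerate}
\item The $p$-completions of $\Sp^G$ and $\cD$ are equivalent for every prime $p$.
\item Suppose that $\cD$ is a module over $\Sp^G$ and that $\Phi(G/H_+)\cong G/H_+\wedge\Phi(\bS)$ for each closed subgroup $H$. Then $-\wedge\Phi(\bS)\colon\Sp^G\to\cD$ is an equivalence.
\end{enumerate}
\end{thm}

Part (2) is the $\infty$-categorical form of Patchkoria's conjecture \cite[Conjecture 1.1.2]{Pat16}, extended from finite groups to all compact Lie groups. It also drops his requirement that the isomorphisms respect restrictions, conjugations and transfers. For the circle we need no module structure at all.

\begin{thm}[\textbf{Integral $S^1$-equivariant Rigidity Theorem}]\label{main:circle}
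The $S^1$-equivariant stable homotopy category is rigid.
\end{thm}

The proofs in \cite{Sch07,Roi07,BR,Pat16} analyse the endomorphisms of a set of generators. Uniqueness theorems in algebra, such as \cite{LO,Ant,CNS}, typically use generators with no negative extensions. We proceed differently. Suppose that a countable triangulated category has the following property: for all objects $X$, $Y$ and $Z$ there is a map $C\to X$ with $[Z,C]=0$ which is injective on maps into $Y$. We show that any countable diagram in a model can then be approximated by diagrams whose coherence is forced by the homotopy category. A triangulated equivalence has to transport such diagrams, and this is enough to lift it. Obtaining coherence from contractible spaces of choices is an old idea, compare the centric diagrams of Dwyer and Kan \cite{DK92}. The work lies in producing the approximations.

For global spectra the objects $C$ come from Dress's idempotents in the Burnside rings of large alternating groups. For torsion $G$-spectra they come from the vanishing of maps from $H\bF_p$ to suspension spectra, together with a finiteness theorem of tom Dieck. No Toda brackets are computed, and Schwede's theorem is not used.

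We do not prove that the hypotheses of Theorem \ref{main:lie}(2) can be removed for every compact Lie group. We return to this at the end of the paper.

\subsection*{Organisation}
Section \ref{sec:prelim} fixes our conventions. Section \ref{sec:lifting} contains the lifting theorem on which everything else depends.

In Section \ref{sec:global} we apply it to global spectra and obtain Theorem \ref{main:global}. In Section \ref{sec:torsion} we apply it to torsion $G$-spectra, which gives the first part of Theorem \ref{main:lie}.

The second part is proved in Section \ref{sec:lie}, and the circle group is the subject of Section \ref{sec:circle}.

\section{Stable \texorpdfstring{$\infty$}{infinity}-categories and generators}\label{sec:prelim}

We use the language of \cite{HTT,HA}. In a stable $\infty$-category $\cC$ we write $\map(X,Y)$ for the mapping spectrum, $[X,Y]$ for its $\pi_0$, and $X/m$ for the cofibre of multiplication by $m$. The compact objects form $\cC^\omega$. Ring spectra are $E_1$-rings.

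If $\cC$ is compactly generated, a \emph{model} of $\Ho(\cC)$ is a presentable stable $\infty$-category $\cD$ with a triangulated equivalence $\Phi\colon\Ho(\cC)\to\Ho(\cD)$. Compactness and generation are visible in the homotopy category. So $\cD\simeq\Ind(\cD^\omega)$, and $\Phi$ restricts to compact objects.

Our results imply rigidity in the sense of Quillen equivalences used in \cite{BR}. Indeed, a proper, cofibrantly generated, simplicial, stable model category with compact generators is Quillen equivalent to a combinatorial simplicial one \cite{SS03}. Two such with equivalent underlying $\infty$-categories are joined by a zig-zag of Quillen equivalences \cite[Section A.3.7]{HTT}.

\begin{definition}
A triangulated category is \textbf{countable} if it has countably many isomorphism classes of objects and all its morphism groups are countable.
\end{definition}

Countably many objects with countable graded morphism groups generate a countable thick subcategory.

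A functor $\lambda\colon K\to\cA$ is a \emph{localisation} if, for each $\infty$-category $\cB$, it identifies $\Fun(\cA,\cB)$ with the full subcategory of functors $K\to\cB$ that invert all arrows inverted by $\lambda$.

\begin{theorem}[Barwick--Kan, Lurie]\label{poset}
Let $\cA$ be a stable $\infty$-category with $\Ho(\cA)$ countable. Then there is a countable poset $K$ and a localisation $\lambda\colon K\to\cA$.
\end{theorem}

Every $\infty$-category is a localisation of a poset, see \cite{BK12} or \cite[Tag 02MD]{Ker}. The poset is constructed by subdivision, and it is countable if we start from a countable simplicial set. We may do so here, since all homotopy groups of the mapping spaces of $\cA$ are countable.

We also need torsion objects. For $\cC$ compactly generated, let $\cC_\tor$ be the localising subcategory generated by the $X/p$, with $X$ compact and $p$ prime. Its compact objects form the thick subcategory generated by the $X/p$, so they are preserved by triangulated equivalences. The inclusion of $\cC_\tor$ has the right adjoint
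\[
tX=\colim_j\ \Sigma^{-1}X/j!,
\]
and $\map(tX,tY)\simeq\map(tX,Y)\simeq\map(X,Y)^\wedge$. Here $M^\wedge$ is the product of the $p$-completions of $M$. The category $\cC_\tor$ is the product of its $p$-primary parts, and the $p$-primary part is equivalent to the category of $p$-complete objects of $\cC$, compare \cite{DG02}. Finally, every spectrum $M$ is the pullback of the \emph{arithmetic square}
\[
M^\wedge\longrightarrow (M^\wedge)_\bQ\longleftarrow M_\bQ .
\]

\section{Lifting triangulated equivalences}\label{sec:lifting}

\begin{definition}
A triangulated category has the \textbf{detection property} if for all objects $X$, $Y$ and $Z$ there is a map $u\colon C\to X$ such that $[Z,C]=0$ and
\[
u^*\colon[X,Y]\longrightarrow[C,Y]
\]
is injective.
\end{definition}

\begin{theorem}\label{lifting}
Let $\cA$ and $\cB$ be small stable $\infty$-categories, where $\Ho(\cA)$ is countable and has the detection property. Then every triangulated equivalence $\Phi\colon\Ho(\cA)\to\Ho(\cB)$ is isomorphic, as a triangulated functor, to $\Ho(F)$ for an equivalence $F\colon\cA\to\cB$. Any equivalence $F'$ with $\Ho(F')\cong\Phi$ is naturally equivalent to $F$.
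\end{theorem}

The proof takes up this section. Choose $\lambda\colon K\to\cA$ as in Theorem \ref{poset}, and let $T_1,T_2,\dots$ list the objects of $\cA$ up to equivalence. Put $P=K\times\mathbb{N}^{op}$, so that $(k,n)\leq(k',n')$ means $k\leq k'$ and $n\geq n'$. We call $n$ the \emph{level} of $(k,n)$. Let $P^+$ be $P$ with a greatest element $\top$ adjoined. Define a diagram $X^0\colon P^+\to\cA$ by
\[
X^0_{(k,n)}=\lambda(k),\qquad X^0_\top=0 .
\]
Our first step is to perturb this diagram.

\begin{lemma}\label{perturb}
There is a sequence $X^0\to X^1\to\cdots$ in $\Fun(P^+,\cA)$ whose colimit $X^\infty\colon P^+\to\Ind(\cA)$ has the following properties.
\begin{enumerate}
\item If $r\in P$ has level at least $j$, then $[T_j,X^0_r]\to[T_j,X^\infty_r]$ is bijective.
\item For $r\leq s$ in $P$ and $i\in\bZ$, the map of towers
\[
\big\{[\Sigma^iX^m_r,X^\infty_s]\big\}_m\longrightarrow\big\{[\Sigma^iX^m_r,X^\infty_\top]\big\}_m
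\]
is a pro-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y^m_s$ for the cofibre of $X^m_s\to X^m_\top$, where $m\leq\infty$. For (2) it suffices to make all the towers $\{[\Sigma^iX^m_r,Y^\infty_s]\}_m$ pro-zero. Choose a sequence $(r_m,s_m,i_m)_{m\geq0}$ of triples, with $r_m\leq s_m$ in $P$ and $i_m\in\bZ$, in which every such triple occurs infinitely often.

Suppose that $X^0,\dots,X^m$ have been constructed, and write $(r,s,i)$ for the $m$th triple. Let $\mathcal{S}_m$ be the finite set consisting of
\begin{itemize}
\item the objects $T_j$ with $j$ at most the level of $r$,
\item the objects $\Sigma^{i_l}X^{l+1}_{r_l}$ with $l<m$.
\end{itemize}
Apply the detection property, with $Z$ the sum of the $T\oplus\Sigma^{-1}T$ for $T\in\mathcal{S}_m$. We obtain $u\colon C_m\to X^m_r$ such that $u^*$ is injective on $[X^m_r,\Sigma^{-i}Y^m_s]$ and
\begin{equation}\label{invisible}
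[T,C_m]=[T,\Sigma C_m]=0\qquad\text{for all }T\in\mathcal{S}_m .
\end{equation}
Let $r_!C_m$ be the left Kan extension of $C_m$ along $\{r\}\to P^+$. Its value at $v$ is $C_m$ if $v\geq r$, and zero otherwise. Define $X^{m+1}$ to be the cofibre of the map $r_!C_m\to X^m$ adjoint to $u$.

This step changes only the vertices $v\geq r$. For $v\in P$ their level is at most that of $r$, so \eqref{invisible} gives (1).

The map $Y^m_v\to Y^{m+1}_v$ is an equivalence if $v\geq r$, and has fibre $C_m$ otherwise. In particular $Y^m_s\simeq Y^{m+1}_s$. Hence the injectivity of $u^*$ shows that the top map in the square
\[
\begin{array}{ccc}
[\Sigma^iX^{m+1}_r,Y^{m+1}_s]&\longrightarrow&[\Sigma^iX^{m}_r,Y^{m+1}_s]\\
\big\downarrow&&\big\downarrow\\
{[\Sigma^iX^{m+1}_r,Y^{\infty}_s]}&\longrightarrow&[\Sigma^iX^{m}_r,Y^{\infty}_s]
\end{array}
\]
is zero. The object $\Sigma^iX^{m+1}_r$ belongs to $\mathcal{S}_{m'}$ for every $m'>m$, so the left map is bijective by \eqref{invisible}. Therefore the bottom map is zero. For each triple this happens for infinitely many $m$, which proves (2).
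\end{proof}

Property (2) concerns only the homotopy category. We now use it to carry $X^\infty$ across $\Phi$.

\begin{proposition}\label{transport}
There is a functor $F\colon\cA\to\cB$ with $\Ho(F)\cong\Phi$. Every equivalence $F'$ with $\Ho(F')\cong\Phi$ is naturally equivalent to $F$.
\end{proposition}

\begin{proof}
Write $x^m_{rs}\colon X^m_r\to X^m_s$ for the structure maps. Choose a homotopy colimit $Z_\top\in\Ind(\cB)$ of the sequence $\Phi X^m_\top$, with its maps $e^m_\top\colon\Phi X^m_\top\to Z_\top$. By a \emph{realisation} of $r\in P$ we mean a homotopy colimit $Z_r$ of the sequence $\Phi X^m_r$, with its maps $e^m_r$, together with a map $z_r\colon Z_r\to Z_\top$ satisfying
\[
z_r\, e^m_r=e^m_\top\,\Phi(x^m_{r\top})\qquad\text{for all }m
\]
in the homotopy category. Realisations exist by the Milnor sequence.

Let $Z_r$ and $Z_s$ be any realisations of $r\leq s$. For $T\in\cA$ we have
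\[
[\Phi T,Z_s]=\colim_m\,[\Phi T,\Phi X^m_s]\cong[T,X^\infty_s],
\]
naturally in $T$ and compatibly with the maps to the vertex $\top$. So by Lemma \ref{perturb}(2), $z_s$ induces pro-isomorphisms
\[
\big\{[\Sigma^i\Phi X^m_r,Z_s]\big\}_m\longrightarrow\big\{[\Sigma^i\Phi X^m_r,Z_\top]\big\}_m .
\]
These induce isomorphisms on $\lim$ and $\lim^1$. Hence $\map(Z_r,Z_s)\to\map(Z_r,Z_\top)$ is an equivalence, and \emph{the space of maps $Z_r\to Z_s$ over $Z_\top$ is contractible}. Such a map $f$ satisfies
\begin{equation}\label{compatible}
f\,e^m_r=e^m_s\,\Phi(x^m_{rs})\qquad\text{for all }m,
\end{equation}
because the two sides define elements of $\lim_m[\Phi X^m_r,Z_s]$ with the same image in $\lim_m[\Phi X^m_r,Z_\top]$.

Let $\mathcal{R}$ be the full subcategory of $P\times\Ind(\cB)_{/Z_\top}$ on the pairs $(r,Z_r)$ where $Z_r$ is a realisation of $r$. We have just shown that the projection $\mathcal{R}\to P$ is an equivalence. It therefore has a section, unique up to equivalence, and this gives a functor $Z\colon P\to\Ind(\cB)$. Define
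\[
F_K\colon K\longrightarrow\Ind(\cB),\qquad F_K(k)=\lim_n Z_{(k,n)} .
\]
For $T\in\cB$, Lemma \ref{perturb}(1) shows that $e^0_{(k,n)}$ induces a bijection $[T,\Phi\lambda(k)]\to[T,Z_{(k,n)}]$ for large $n$. By \eqref{compatible} these maps are compatible as $k$ and $n$ vary. The Milnor sequence now gives
\[
[T,F_K(k)]\cong[T,\Phi\lambda(k)],
\]
naturally in $T$ and $k$. The identity of $T=\Phi\lambda(k)$ thus yields an equivalence $\Phi\lambda(k)\to F_K(k)$, which is natural in $k$ in the homotopy category.

It follows that $F_K$ takes values in $\cB$ and inverts every arrow that $\lambda$ inverts. So $F_K\simeq F\lambda$ for a functor $F\colon\cA\to\cB$. The universal property of $\lambda$, applied with target $\Ho(\cB)$, gives $\Ho(F)\cong\Phi$.

Now let $F'$ be an equivalence with $\Ho(F')\cong\Phi$, extended to $\Ind$-objects. We may identify $F'X^\infty_\top$ with $Z_\top$, compatibly with the $e^m_\top$. Then $F'X^\infty$ is a section of $\mathcal{R}\to P$, so its restriction to $P$ is equivalent to $Z$. By Lemma \ref{perturb}(1), the natural map $\lambda(k)\to\lim_nX^\infty_{(k,n)}$ is an equivalence. Hence $F'\lambda\simeq F_K$, and so $F'\simeq F$.
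\end{proof}

We have not yet shown that $F$ is exact. This needs one more use of the detection property.

\begin{proof}[Proof of Theorem \ref{lifting}]
Take $F$ from Proposition \ref{transport} and identify $\Ho(F)$ with $\Phi$. Since $F$ preserves zero objects, there is an assembly map $a\colon\Sigma FX\to F\Sigma X$. The triangulated functor $\Phi$ comes with an isomorphism $\theta\colon F\Sigma X\to\Sigma FX$. We claim that $\theta a=1$.

Choose $u\colon C\to X$ by the detection property with $Y=Z=X$, and let $f\colon X\to X'$ be its cofibre. Then
\[
f_*\colon[X,X]\to[X,X']\ \text{ is injective},\qquad f^*\colon[X',X]\to[X,X]\ \text{ is zero}.
\]
The same holds for $Ff$ and $\Sigma Ff$, because $\Phi$ is an equivalence. Form cofibre sequences
\[
X\xrightarrow{f}X'\xrightarrow{g}V\xrightarrow{h}\Sigma X,
\qquad
FX\xrightarrow{Ff}FX'\xrightarrow{g'}V'\xrightarrow{h'}\Sigma FX .
\]
Applying $F$ to the two pushout squares that define the first sequence gives a comparison map $c\colon V'\to FV$ with $cg'=Fg$ and $(Fh)c=ah'$. The triangle $(Ff,Fg,\theta\circ Fh)$ is distinguished. So the pair $(1_{FX'},c)$ extends to a morphism of triangles, which means that there is an endomorphism $b$ of $\Sigma FX$ with
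\[
bh'=\theta(Fh)c=\theta ah',\qquad(\Sigma Ff)\,b=\Sigma Ff .
\]
The second equation forces $b=1$. The first then shows that $1-\theta a$ factors through $\Sigma Ff$, so it is zero. This proves the claim.

A functor of stable $\infty$-categories is exact if it preserves zero objects and its assembly maps are equivalences \cite[Corollary 1.4.2.14]{HA}. So $F$ is exact, and $\theta a=1$ says that $\Ho(F)=\Phi$ as triangulated functors. An exact functor which is an equivalence on homotopy categories is an equivalence. Uniqueness was shown in Proposition \ref{transport}.
\end{proof}

\section{Rigidity for global spectra}\label{sec:global}

We recall what we need from \cite[Chapter 4]{Sch18}. An $\infty$-categorical account is given in \cite{LNP}.

A global space $A$ has a fixed point space $A^H$ for each compact Lie group $H$, contravariantly in continuous homomorphisms. A $K$-space $A$ has a global quotient $A\quot K$, with
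\[
(A\quot K)^H=\{(\alpha,x)\mid\alpha\in\Hom(H,K),\ x\in A^{\alpha(H)}\}_{hK}.
\]
The global classifying space is $\Bgl K=*\quot K$, and we put $b_K=\Sigma^\infty_+\Bgl K$. We use the following facts.
\begin{itemize}
\item The $b_K$ are compact generators of $\Gl$. A tautological class $\tau_K\in\pi_0^K(b_K)$ exhibits $b_K$ as representing $\pi_0^K$.
\item There is an equivalence $b_G\wedge b_K\simeq b_{G\times K}$ which takes the external product of $\tau_G$ and $\tau_K$ to $\tau_{G\times K}$.
\item The forgetful functor $U_K\colon\Gl\to\Sp^K$ is symmetric monoidal and commutes with $\Sigma^\infty_+$. It has a left adjoint $L_K$, and $L_K\Sigma^\infty_+A\simeq\Sigma^\infty_+(A\quot K)$.
\end{itemize}
The last formula holds because $U_K$ commutes with $\Omega^\infty$ and $-\quot K$ is the unstable left adjoint. There are countably many compact Lie groups up to isomorphism, and each $\pi_*^G(b_K)$ is countable by the tom Dieck splitting. So the homotopy category of compact global spectra is countable.

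We say that a finite group is \emph{involved} in $G$ if it is a quotient of a closed subgroup of $G$.

\begin{lemma}\label{jordan}
Only finitely many alternating groups $A_N$ are involved in a given compact Lie group $G$.
\end{lemma}

\begin{proof}
By Jordan's theorem there is a number $J$ such that each finite subgroup of $G$ has a normal abelian subgroup of index at most $J$. Suppose that $H\leq G$ maps onto $A_N$, with $N\geq5$. Some finite subgroup of $H$ meets every component \cite[Lemme 5.11]{BS64}, and it also maps onto $A_N$. Its normal abelian subgroups have trivial image, so $|A_N|\leq J$.
\end{proof}

\begin{theorem}[Dress \cite{Dre69}]
If $\Gamma$ is a finite perfect group, then its Burnside ring $\pi_0^\Gamma(\bS)$ contains an idempotent $e$ which has degree $1$ on $\Gamma$-fixed points and degree $0$ on the fixed points of every proper subgroup.
\end{theorem}

Put $E_\Gamma=L_\Gamma(e\bS)$. It is a retract of $L_\Gamma\bS=b_\Gamma$, so it is compact. Let $\epsilon\colon E_\Gamma\to b_\Gamma\to\bS$ be the map induced by $\Bgl\Gamma\to*$.

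\begin{proposition}\label{dresscover}
Let $\Gamma$ be a non-abelian finite simple group which is involved in neither $G$ nor $K$. Then $\map(b_G,E_\Gamma\wedge b_K)=0$, and
\[
\epsilon^*\colon\map(b_G,b_K)\longrightarrow\map(E_\Gamma\wedge b_G,b_K)
\]
is an equivalence.
\end{proposition}

\begin{proof}
Let $\mathcal{P}$ be the family of proper subgroups of $\Gamma$. Comparing geometric fixed points gives $e\bS\simeq\Sigma^\infty\widetilde{E}\mathcal{P}$. So $E_\Gamma$ is the cofibre of
\[
\Sigma^\infty_+(E\mathcal{P}\quot\Gamma)\longrightarrow\Sigma^\infty_+\Bgl\Gamma .
\]
If $H\leq G$, then no homomorphism $\alpha\colon H\to\Gamma$ is onto, so each $(E\mathcal{P})^{\alpha(H)}$ is contractible. Thus $E\mathcal{P}\quot\Gamma\to\Bgl\Gamma$ is an equivalence of underlying $G$-spaces. It follows that $U_GE_\Gamma=0$. Hence $U_G(E_\Gamma\wedge b_K)=0$, which gives the first claim.

The object $E_\Gamma$ is the image of the idempotent endomorphism of $b_\Gamma$ that sends $\tau_\Gamma$ to $e\tau_\Gamma$. So $E_\Gamma\wedge b_G$ represents $e'\pi_0^{\Gamma\times G}$, where $e'$ is the pullback of $e$ to $\Gamma\times G$. On homotopy groups, $\epsilon^*$ is inflation followed by multiplication by $e'$:
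\begin{equation}\label{inflation}
\pi_*^G(b_K)\longrightarrow e'\pi_*^{\Gamma\times G}(b_K).
\end{equation}

The idempotent $e'$ has degree $1$ at the closed subgroups $L\leq\Gamma\times G$ which project onto $\Gamma$, and degree $0$ at the others. For such an $L$, the subgroup $L\cap\Gamma$ is normal in $\Gamma$. It is nontrivial, as otherwise $L$ would embed in $G$ and $\Gamma$ would be involved in $G$. So these $L$ are exactly the subgroups containing $\Gamma$. Consequently $e'\bS\simeq\Sigma^\infty\widetilde{E}\cF[\Gamma]$, where $\cF[\Gamma]$ is the family of subgroups that do not contain $\Gamma$.

By \cite[Section II.9]{LMS}, passage to $\Gamma$-fixed points is therefore an isomorphism
\[
e'\pi_*^{\Gamma\times G}(\Sigma^\infty_+A)\cong\pi_*^G(\Sigma^\infty_+A^\Gamma)
\]
for every $(\Gamma\times G)$-space $A$. Take $A=U_{\Gamma\times G}\Bgl K$. Then \eqref{inflation} becomes the map induced by the inflation map of $G$-spaces $U_G\Bgl K\to A^\Gamma$. On $H$-fixed points this is
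\[
\Hom(H,K)_{hK}\longrightarrow\Hom(\Gamma\times H,K)_{hK}.
\]
It is an equivalence, because every homomorphism $\Gamma\to K$ is trivial.
\end{proof}

We can now prove a more general form of Theorem \ref{main:global}. Let $\cG$ be a class of compact Lie groups which contains the finite groups and is closed under finite products. Write $\Gl_\cG$ for the localising subcategory generated by the $b_G$ with $G\in\cG$. The main cases are all compact Lie groups and all finite groups.

\begin{theorem}\label{globalgeneral}
Let $R$ be a ring spectrum with countable homotopy groups and put $\cC=\Gl_\cG\otimes\Mod_R$. Let $\cD$ be a compactly generated stable $\infty$-category. Then every triangulated equivalence $\Ho(\cC^\omega)\to\Ho(\cD^\omega)$ is induced by an equivalence $\cC\to\cD$, which is unique up to natural equivalence.
\end{theorem}

\begin{proof}
The objects $b_G\otimes R$ with $G\in\cG$ are compact generators of $\cC$. For $V,W\in\Gl_\cG$ with $V$ compact we have
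\[
\map(V\otimes R,W\otimes R)\simeq\map(V,W)\wedge R .
\]
So $\Ho(\cC^\omega)$ is countable. Smashing with $E_{A_N}$ preserves $\cC^\omega$, by our assumptions on $\cG$.

Consider the following statement about a pair of compact objects $X$ and $Y$: for all sufficiently large $N$, the spectrum $\map(X,E_{A_N}\wedge Y)$ vanishes and
\[
\epsilon^*\colon\map(X,Y)\longrightarrow\map(E_{A_N}\wedge X,Y)
\]
is an equivalence. It holds for pairs of generators by Lemma \ref{jordan} and Proposition \ref{dresscover}. It is preserved by shifts, cofibres and retracts in either variable, so it holds for all pairs.

Given compact $X$, $Y$ and $Z$, the map $E_{A_N}\wedge X\to X$ for large $N$ therefore verifies the detection property. Now apply Theorem \ref{lifting} and pass to $\Ind$-objects.
\end{proof}

\begin{ex}
Let $R$ be the $K$-local sphere at a prime $p\geq5$. Then $\Ho(\Mod_R)$ has an exotic algebraic model \cite{Fra96,Pat17}, whereas $\Ho(\Gl\otimes\Mod_R)$ has only one model.
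\end{ex}

\section{Torsion \texorpdfstring{$G$}{G}-spectra}\label{sec:torsion}

From now on $G$ is a compact Lie group. We cannot expect the detection property for all compact $G$-spectra. Already for the trivial group, $[\bS,C]=0$ forces $[C,\bS]$ to be finite. We will show that the property does hold for compact torsion $G$-spectra. We need two known results.

\begin{theorem}[tom Dieck]\label{tomdieck}
Let $H$ be a compact Lie group, and put $WL=N_H(L)/L$ for a closed subgroup $L$.
\begin{enumerate}
\item The $H$-fixed points of the equivariant sphere split as
\[
\bS^H\simeq\bigvee_{(L)}\Sigma^\infty\big(EWL_+\wedge_{WL}S^{\mathrm{ad}(WL)}\big),
\]
where $L$ runs over the countably many conjugacy classes of closed subgroups.
\item The number of components of $WL$ is bounded independently of $L$.
\end{enumerate}
\end{theorem}

See \cite[Section V.11]{LMS} for (1) and \cite{tD77} for (2). There are only finitely many compact Lie groups of bounded dimension with a bounded number of components. Indeed, there are finitely many choices of identity component $W_0$ and component group $\pi$. There are finitely many conjugacy classes of homomorphisms from $\pi$ to the arithmetic group $\mathrm{Out}(W_0)$, and each $H^2(\pi;Z(W_0))$ is finite. So \emph{only finitely many homotopy types occur among the summands in (1)}.

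\begin{theorem}[Hopkins--Ravenel]\label{harmonic}
For a pointed space $A$ and a prime $p$ we have $\map(H\bF_p,\Sigma^\infty A_{(p)})=0$.
\end{theorem}

This holds because suspension spectra are harmonic \cite{HR92}, while $H\bF_p$ is acyclic for every Morava $K$-theory of finite height \cite{Rav84}. The case of finite complexes goes back to Margolis \cite{Mar74} and Lin \cite{Lin76}.

\begin{proposition}\label{torsiondetect}
The homotopy category of compact objects of $\Sp^G_\tor$ is countable and has the detection property.
\end{proposition}

\begin{proof}
Compact $G$-spectra are dualisable, and the duals of the orbits generate them as a thick subcategory. So for compact torsion $X$ and $Y$, the spectrum $\map(X,Y)=(DX\wedge Y)^G$ lies in the thick subcategory of spectra generated by the $\bS^H/p$. By Theorem \ref{tomdieck} it is bounded below and has countable homotopy groups. Countability follows.

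Fix $n\geq0$. Write $\tau_{>n}\bS$ as a sequential colimit of finite spectra $C_j$ with cells in dimensions greater than $n$. Let $D_j$ be the cofibre of $C_j\to\bS$, so that $\colim D_j=\tau_{\leq n}\bS$. Call a spectrum $M$ \emph{negligible} if the tower $\{[\Sigma^iD_j,M]\}_j$ is pro-zero for every $i$. Pro-zero towers are closed under subobjects, quotients and extensions, so negligible spectra form a thick subcategory. As the $D_j$ are finite, a wedge of negligible spectra is negligible provided that only finitely many homotopy types occur in it.

Let $A$ be a pointed space with finitely generated homology in each degree, and put $M=\Sigma^\infty A/p$. Theorem \ref{harmonic} gives
\[
\map(H\bZ,M)\simeq\Sigma\map(H\bF_p,\Sigma^\infty A_{(p)})=0 .
\]
Since $\tau_{\leq n}\bS$ lies in the thick subcategory generated by $H\bZ$, we get $\map(\tau_{\leq n}\bS,M)=0$. By the Milnor sequence, $\lim_j[\Sigma^iD_j,M]=0$. A tower of finite groups with zero limit is pro-zero, so $M$ is negligible.

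Theorem \ref{tomdieck} and the observation after it now show that each $\bS^H/p$ is negligible. Hence $\map(X,Y)$ is negligible for all compact torsion $X$ and $Y$, whichever $n$ we fixed.

Given compact torsion $X$, $Y$ and $Z$, choose $n$ such that $\map(Z,X)$ has no homotopy below degree $-n$. Then
\[
[Z,C_j\wedge X]=\pi_0\big(C_j\wedge\map(Z,X)\big)=0
\]
for all $j$. Choose $j$ such that $[D_j,\map(X,Y)]\to[\bS,\map(X,Y)]$ is zero. Then $C_j\wedge X\to X$ is injective on maps into $Y$.
\end{proof}

Theorem \ref{lifting} now gives the following, which contains Theorem \ref{main:lie}(1).

\begin{corollary}\label{torsionrigid}
Let $(\cD,\Phi)$ be a model of $\Ho(\Sp^G)$. There is an equivalence
\[
F\colon\Sp^G_\tor\longrightarrow\cD_\tor
\]
which induces the triangulated functor $\Phi$ on compact torsion objects.
\end{corollary}

\section{Rigidity for compact Lie groups}\label{sec:lie}

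Let $(\cD,\Phi)$ be any model of $\Ho(\Sp^G)$, and let $H$ be a closed subgroup. Let $\cF$ be the family of subgroups conjugate to a proper subgroup of $H$. We write $\ell=\widetilde{E}\cF\wedge-$ for the localisation of $\Sp^G$ away from the orbits $G/K_+$ with $K\in\cF$. Then $\map(G/H_+,\ell X)$ is the geometric fixed point spectrum $\varphi^HX$. Let $\ell'$ be the localisation of $\cD$ away from the objects $\Phi(G/K_+)$ with $K\in\cF$.

The next lemma draws an integral conclusion from Corollary \ref{torsionrigid}.

\begin{lemma}\label{sphere}
The spectrum $B=\map(\Phi(G/H_+),\ell'\Phi\bS)$ is equivalent to the sphere spectrum. In particular, the unit of any ring structure on $B$ is an equivalence.
\end{lemma}

\begin{proof}
The two localisations are defined in triangulated terms, so $\Phi\ell\bS\cong\ell'\Phi\bS$. Therefore $\pi_*B\cong\pi_*\varphi^H\bS=\pi_*\bS$. Thus $B$ is connective and of finite type, with $\pi_0B\cong\bZ$.

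Both localisations preserve colimits, so they commute with $t$. On torsion objects they are therefore the localisations away from the objects $(G/K_+)/q$ and $\Phi(G/K_+)/q$, for $K\in\cF$ and $q$ prime. The equivalence $F$ of Corollary \ref{torsionrigid} matches these two sets, so $F\ell\simeq\ell'F$. For each prime $p$ we obtain
\[
\map\big((G/H_+)/p,\ \ell\bS/p\big)\simeq\map\big(\Phi(G/H_+)/p,\ \ell'\Phi\bS/p\big).
\]
With $M=D(\bS/p)\wedge\bS/p$, this reads $M\simeq M\wedge B$. By the K\"unneth formula, $H_*(B;\bF_p)$ is one-dimensional.

A generator $\bS\to B$ of $\pi_0B$ is thus an isomorphism on mod $p$ homology for all $p$. Both spectra are connective and of finite type, so it is an equivalence. Finally, the unit of a ring with additive group $\bZ$ is an additive generator.
\end{proof}

A module over $\Sp^G$ means a module in presentable $\infty$-categories. Equivalently, pointed $G$-spaces act on $\cD$ and the representation spheres act invertibly. This is the counterpart of the $G$-equivariant stable model categories of \cite{Pat16}.

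\begin{proof}[Proof of Theorem \ref{main:lie}(2)]
Put $U=\Phi\bS$, and let $\rho$ be right adjoint to $-\wedge U$. By hypothesis the objects $G/H_+\wedge U$ are compact generators of $\cD$. So $\rho$ preserves colimits and is conservative.

The projection map $X\wedge\rho Y\to\rho(X\wedge Y)$ is an equivalence for dualisable $X$, and hence for all $X$. So the unit of the adjunction is $X\wedge\eta$, where $\eta\colon\bS\to\rho U$ is the unit of the endomorphism ring $G$-spectrum of $U$. It suffices to show that $\varphi^H\eta$ is an equivalence for each $H$.

The object $E\cF_+\wedge U$ is built from the $G/K_+\wedge U\cong\Phi(G/K_+)$ with $K\in\cF$. These objects admit no nonzero graded maps to $\widetilde{E}\cF\wedge U$, because $\rho(\widetilde{E}\cF\wedge U)\simeq\widetilde{E}\cF\wedge\rho U$. Hence $\ell'U\simeq\widetilde{E}\cF\wedge U$, and
\[
\varphi^H\rho U\simeq\map(G/H_+\wedge U,\widetilde{E}\cF\wedge U)\simeq\map(\Phi(G/H_+),\ell'\Phi\bS).
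\]
The map $\varphi^H\eta$ is the unit of this ring spectrum, so it is an equivalence by Lemma \ref{sphere}.
\end{proof}

\section{Rigidity for the circle group}\label{sec:circle}

Let $\bT=S^1$ and let $(\cD,\Phi)$ be any model of $\Ho(\Sp^\bT)$. We first treat spectra with finite isotropy, using the arithmetic square, and then attach the sphere.

Put $\cA=(\Sp^\bT)^\omega$ and $\cB=\cD^\omega$. Let $\cA_0$ be the thick subcategory generated by the orbits $X_n=(\bT/C_n)_+$, and $\cB_0$ the one generated by the $\Phi X_n$. We use the following standard calculations.
\begin{itemize}
\item For $X\in\cA_0$ and $Y\in\cA$, each homotopy group of $\map(X,Y)$ is finitely generated.
\item The spectra $\map(X_m,X_n)$ are connective, and $\map(X_n,\bS)_\bQ$ is concentrated in degree zero.
\item Rationally $X_n\simeq\bigoplus_{d\mid n}\sigma_d$. There are no nonzero graded maps between distinct $\sigma_d$, and $\pi_*\End(\sigma_d)$ is an exterior algebra over $\bQ$ on a class $y_d$ of degree one.
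\end{itemize}
The first two follow from $\map(X_n,Y)=Y^{C_n}$. The $\sigma_d$ are the basic cells of Greenlees \cite[Section 2.1]{Gre99}, see also \cite{Shi02}.

Let $F$ be as in Corollary \ref{torsionrigid}. For $X\in\cA$ write $tX=\colim T_j$ with $T_j=\Sigma^{-1}X/j!$. The maps $FT_j\cong\Phi T_j\to\Phi X$ assemble to a map
\[
\iota_X\colon FtX\longrightarrow t\Phi X .
\]
It is bijective on maps from compact torsion objects, so it is an equivalence. Thus $F$ and $\iota$ give equivalences
\begin{equation}\label{completed}
\map(X,Y)^\wedge\simeq\map(\Phi X,\Phi Y)^\wedge .
\end{equation}

\begin{lemma}\label{lattice}
For $X\in\cA_0$ and $Y\in\cA$, the equivalence \eqref{completed} takes the image of any $f\in\pi_*\map(X,Y)$ to the image of $\Phi f$.
\end{lemma}

\begin{proof}
The two classes agree on each $\Phi T_j$, since $F$ induces the triangulated functor $\Phi$ on compact torsion objects. The groups $[\Sigma^i\Phi T_j,\Phi Y]$ are finite, so there is no $\lim^1$ term.
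\end{proof}

\begin{proposition}\label{finiteisotropy}
There is an equivalence $F_0\colon\cA_0\to\cB_0$ with a natural equivalence $Ft\simeq tF_0$. Moreover there are equivalences $F_0X_n\simeq\Phi X_n$ under which its component at $X_n$ is $\iota_{X_n}$.
\end{proposition}

\begin{proof}
Let $\widehat{\cB}\subset\cD_\tor$ be the thick subcategory generated by the $t\Phi X_n$. The functors
\[
\alpha=Ft\colon\cA_0\to\widehat{\cB},\qquad\beta=t\colon\cB_0\to\widehat{\cB}
\]
are both completion on mapping spectra. On a small stable $\infty$-category, let the subscript $\bQ$ denote rationalisation of the mapping spectra followed by idempotent completion. By the arithmetic square, the functors
\[
\cA_0\longrightarrow\widehat{\cB}\times_{\widehat{\cB}_\bQ}(\cA_0)_\bQ,
\qquad
\cB_0\longrightarrow\widehat{\cB}\times_{\widehat{\cB}_\bQ}(\cB_0)_\bQ
\]
are fully faithful. We compare their targets.

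Transporting idempotents and maps by $\Phi$ gives objects $\sigma'_d\in(\cB_0)_\bQ$ and rational splittings $\Phi X_n\simeq\bigoplus_{d\mid n}\sigma'_d$. By Lemma \ref{lattice}, $\iota$ restricts to equivalences $\alpha\sigma_d\simeq\beta\sigma'_d$, and rationally $\iota_{X_n}$ is their sum over $d\mid n$. Let $R_d$ be the endomorphism ring of $\beta\sigma'_d$ in $\widehat{\cB}_\bQ$. We obtain ring maps
\[
\End(\sigma_d)\longrightarrow R_d\longleftarrow\End(\sigma'_d),
\]
under which $y_d$ and $\Phi y_d$ have the same image.

All three rings are rational, with homotopy in degrees zero and one. The first is the $1$-truncation of the free rational ring spectrum on a class of degree one. So homotopy classes of ring maps from it to either of the others correspond bijectively to elements of $\pi_1$. Hence $y_d\mapsto\Phi y_d$ defines an equivalence $\End(\sigma_d)\simeq\End(\sigma'_d)$ over $R_d$.

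The $\sigma_d$ are mutually orthogonal generators, so $(\cA_0)_\bQ$ is the direct sum of the categories of perfect $\End(\sigma_d)$-modules. The same applies to $(\cB_0)_\bQ$ and the $\sigma_d'$. We therefore get an equivalence $(\cA_0)_\bQ\simeq(\cB_0)_\bQ$ over $\widehat{\cB}_\bQ$, whose structure equivalence at $\sigma_d$ is $\iota$.

This identifies the two pullbacks over $\widehat{\cB}$. By the description of $\iota_{X_n}$ above, it takes $X_n$ to $\Phi X_n$. So it restricts to the required equivalence between the thick subcategories that these objects generate.
\end{proof}

We regard objects of $\Ind(\cA_0)$ as exact functors $\cA_0^{op}\to\Sp$.

\begin{lemma}\label{module}
The objects $M=\map(-,\bS)$ and $M'=\map(F_0-,\Phi\bS)$ of $\Ind(\cA_0)$ are equivalent.
\end{lemma}

\begin{proof}
Proposition \ref{finiteisotropy} and $\iota_\bS$ give equivalences
\[
M^\wedge\simeq\map(t-,t\bS)\simeq\map(tF_0-,t\Phi\bS)\simeq(M')^\wedge .
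\]
Let $N$ be the rationalisation of this object. The functors $M_\bQ$, $M'_\bQ$ and $N$ take each $X_n$ to a spectrum concentrated in degree zero. As the spectra $\map(X_m,X_n)$ are connective, such functors form the heart of a $t$-structure. This heart is the abelian category of additive presheaves on the full subcategory of $\Ho(\cA_0)$ spanned by the $X_n$. By Lemma \ref{lattice}, $M_\bQ$ and $M'_\bQ$ are the same subobject of $N$ there. The arithmetic square gives $M\simeq M'$.
\end{proof}

It remains to see that these data determine the model. The argument is a categorical form of the Tate square.

\begin{proof}[Proof of Theorem \ref{main:circle}]
Take $H=\bT$ in Section \ref{sec:lie}, so that $\ell'$ is the localisation away from $\cB_0$. For $X\in\cB$, let $\gamma X\in\Ind(\cB_0)\subset\cD$ be the fibre of $X\to\ell'X$. It is the restriction of $\map(-,X)$ to $\cB_0$. Form the Verdier quotient $\mathcal{Q}=\Ind(\cB_0)/\cB_0$. We claim that the functor
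\begin{equation}\label{tate}
\cB\longrightarrow\Ind(\cB_0)\times_{\mathcal{Q}}\cB/\cB_0
\end{equation}
induced by $\gamma$ is fully faithful.

By \cite[Theorem I.3.3]{NS18}, the fibre of the map from $\map(X,Y)$ to the mapping spectrum in a quotient by $\cB_0$ is $\colim_{T\to Y}\map(X,T)$, with $T\in\cB_0$. The indexing categories for $Y$ and $\gamma Y$ agree. So it is enough that $\map(X,T)\to\map(\gamma X,T)$ is an equivalence, that is, $\map(\ell'X,T)=0$. This is a statement about the triangulated category, so we may check it in $\Sp^\bT$. There it holds because $DT\wedge\widetilde{E}\cF=0$ for $T\in\cA_0$. The claim follows.

The quotient $\cB/\cB_0$ is generated as a thick subcategory by $\Phi\bS$, whose endomorphism ring there is the sphere spectrum by Lemma \ref{sphere}. So $\cB/\cB_0\simeq\Sp^\omega$. An exact functor out of $\Sp^\omega$ is determined by its value on the sphere, so the functor $\cB/\cB_0\to\mathcal{Q}$ is determined by the object $\gamma\Phi\bS$.

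The image of \eqref{tate} is the thick subcategory generated by the pairs $(T,0)$ with $T\in\cB_0$ and the pair $(\gamma\Phi\bS,\bS)$ with its tautological gluing. Thus $\cB$ is determined by the $\infty$-category $\cB_0$ together with the object $\gamma\Phi\bS$ of $\Ind(\cB_0)$.

The same reasoning applies to $\cA$. Proposition \ref{finiteisotropy} and Lemma \ref{module} identify the two sets of data. Hence $\cA\simeq\cB$, and so $\Sp^\bT\simeq\cD$.
\end{proof}

We leave open whether $\Ho(\Sp^G)$ is rigid for every compact Lie group $G$ with no hypothesis on the model. By Corollary \ref{torsionrigid}, an exotic model could differ from $\Sp^G$ only in its rationalisation and in the way this is glued to the torsion part. For the circle the gluing was fixed by its effect on homotopy groups. This argument does not extend to higher rank, where the rational group ring of a torus has automorphisms that are invisible on its homotopy groups.

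\end{document}
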